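\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Uniform estimates of the Szeg\"o and Bergman kernels]
{Uniform estimates of the Szeg\"o and Bergman kernels
on smooth pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Szeg\"o and Bergman kernels of every smooth bounded
pseudoconvex domain in $\C^n$ up to a factor $\delta^{\pm\eps}$, uniformly up
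to the boundary. They are given by a universal semialgebraic function of a
finite jet of the defining function. We also find the best exponent for a
uniform lower bound near each boundary point. There is no finite type
assumption and no restriction on the approach to the boundary.

\bigskip
\noindent{\sc Mathematics Subject Classification} (2020): 32A25, 32A35, 32T27,
32U35, 14P10.

\smallskip
\noindent{\sc Keywords}: Szeg\"o kernel, Bergman kernel, pluricomplex Green
function, polynomial polyhedron, order of contact
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $C^\infty$
boundary, $\rho$ a smooth defining function, and $\delta$ the boundary
distance. The sizes of the Bergman kernel $K_\Omega(z)$ and the Szeg\"o kernel
$S_\Omega(z)$ on the diagonal are classical in the strongly pseudoconvex case
(cf.\ \cite{Hormander}, \cite{Fefferman}, \cite{BS}). For weakly pseudoconvex
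domains the model result is due to Catlin.

\begin{theorem}[cf. \cite{Catlin}]\label{th:catlin}
Let $n=2$ and let $p\in\partial\Omega$ have finite type $m$. Then near $p$,
$$
K_\Omega(z)\asymp\delta(z)^{-2}\sum_{l=2}^m\big(C_l(z)/\delta(z)\big)^{2/l},
$$
where $C_l$ is the largest modulus of a complex tangential derivative of order
$l-2$ of the Levi form.
\end{theorem}

This estimate is uniform in $z$, and its right side is algebraic in finitely
many derivatives of $\rho$. In higher dimensions there are estimates of the
same kind for special classes, such as convex domains of finite type
\cite{McNeal}. Non-tangential results are available at $h$-extendible points
\cite{BSY}, \cite{DH}, for model domains described by a Newton polyhedron
\cite{Kamimoto}, and for domains defined by sums of squares of holomorphic
functions \cite{ChenLee}. Chen and Lee point out that they have no uniform
estimates even for the last class \cite[Remark 7]{ChenLee}. This leads to

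\begin{problem}\label{pr:1}
Is there an analogue of Theorem \ref{th:catlin}, for $K_\Omega$ and for
$S_\Omega$, on all smooth bounded pseudoconvex domains in $\C^n$?
\end{problem}

We answer this up to an arbitrarily small power of $\delta$. Let $T^N_z\rho$
denote the Taylor polynomial of degree $N$ of $w\mapsto\rho(z+w)$ at $w=0$.

\begin{theorem}\label{th:main}
For every $n$ and $\eps>0$ there exist an integer $N$ and a positive
semialgebraic function $F$ on the space of real polynomials of degree $\le N$
on $\C^n$ with the following property. If $\Omega\subset\C^n$ is any smooth
bounded pseudoconvex domain with smooth defining function $\rho$, then
\begin{equation}\label{eq:main}
\delta(z)^{\eps}\le\frac{K_\Omega(z)}{F(T^N_z\rho)}\le\delta(z)^{-\eps},
\qquad
\delta(z)^{\eps}\le\frac{S_\Omega(z)}{\delta(z)F(T^N_z\rho)}\le\delta(z)^{-\eps}
\end{equation}
for all $z\in\Omega$ sufficiently close to $\partial\Omega$. This remains true
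if the coefficients of $T^N_z\rho$ are changed by at most $\delta(z)^2$.
\end{theorem}

\begin{remark}
The function $F$ is the finite-dimensional min-max \eqref{eq:F}. Some loss in
\eqref{eq:main} is unavoidable, because flat terms of $\rho$ may change the
kernel by an unbounded factor (cf.\ \cite{Kamimoto23}). We do not prove that
the loss can be removed for domains of finite type.
\end{remark}

In particular there is a growth exponent along tangential curves.

\begin{corollary}\label{co:curve}
Let $z:[0,1]\to\overline\Omega$ be a $C^\infty$ curve such that $\rho(z(s))$
vanishes to positive finite order at $s=0$. Then the limits
$$
\lim_{s\to0^+}\frac{\log K_\Omega(z(s))}{|\log\delta(z(s))|}
=1+\lim_{s\to0^+}\frac{\log S_\Omega(z(s))}{|\log\delta(z(s))|}
$$
exist.
\end{corollary}

The estimates of Catlin and McNeal compare $K_\Omega(z)$ with the reciprocal
volume of a polydisc centered at $z$. In general such a comparison fails by a
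power of $\delta$. We write $\B^k$ for the unit ball of $\C^k$.

\begin{proposition}\label{pr:example}
In the domain
$$
\Omega=\{|w|^2+|xy|^2+|xu^2|^2+|x|^{16}+|y|^{16}+|u|^{16}<1\}\subset\C^4
$$
there is a curve of points $z\to(1,0,0,0)$ such that
$$
K_\Omega(z)\,|\det\Psi'(0)|^2\le C\delta(z)^{1/16}|\log\delta(z)|^2
$$
for all holomorphic maps $\Psi:\B^4\to\Omega$ with $\Psi(0)=z$.
\end{proposition}

We turn to lower bounds. Wu and Xing \cite{WuXing} proved that
$S_\Omega\gtrsim\delta^{-1/3}$ non-tangentially when $n=2$. Recently Xing
\cite{Xing} obtained $S_\Omega\gtrsim\delta^{-1}|\log\delta|^{-1-\eps}$ in all
dimensions. These bounds do not take the geometry of the boundary into account.

\begin{problem}\label{pr:2}
Given $p\in\partial\Omega$, for which $\kappa$ does
$S_\Omega\gtrsim\delta^{-\kappa}$ hold in a full neighborhood of $p$ in
$\Omega$? Can the kernel grow at a smaller rate tangentially than along the
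normal?
\end{problem}

The answer is expressed by the following invariant.

\begin{definition}
Let $J_m\cong\C^{nm}$ be the space of polynomial maps $\C\to\C^n$ of degree
$<m$. Let $c_m(p)$ be the real codimension in $J_m$ of the real algebraic set
$$
X_m(p)=\{\gamma\in J_m:\ \gamma(0)=p,\ \rho(\gamma(\zeta))=O(|\zeta|^m)\},
$$
and put $\mu(p)=\inf_{m\ge1}c_m(p)/m$.
\end{definition}

\begin{theorem}\label{th:lower}
Let $\Omega\subset\C^n$ be a smooth bounded pseudoconvex domain and
$p\in\partial\Omega$. Then
$$
\liminf_{\Omega\ni z\to p}\frac{\log K_\Omega(z)}{|\log\delta(z)|}=\mu(p),
\qquad
\liminf_{\Omega\ni z\to p}\frac{\log S_\Omega(z)}{|\log\delta(z)|}=\mu(p)-1,
$$
where the approach is unrestricted. Both values are attained along every
non-tangential approach.
\end{theorem}

\begin{corollary}\label{co:type}
The function $\mu$ is lower semicontinuous on $\partial\Omega$. If $p$ has
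D'Angelo type $T\le\infty$, then $\mu(p)\ge2+2(n-1)/T$. Hence for every
$\eps>0$ there is a neighborhood $U$ of $p$ such that
$$
S_\Omega(z)\ge\delta(z)^{-1-\frac{2(n-1)}{T}+\eps},\qquad z\in U\cap\Omega.
$$
\end{corollary}

Note that $U$ may contain points of type larger than $T$ \cite{DAngelo}. The
exponent is optimal for $\{|z_1|^T+\dots+|z_{n-1}|^T+|z_n|^2<1\}$ with $T$ even.
For $T=\infty$ the last inequality is weaker than Xing's.

Both theorems rest on Proposition \ref{pr:poly}. It shows that a sublevel set
of the pluricomplex Green function can be enclosed, inside $\Omega$, by the
projection of a polynomial polyhedron whose degree is independent of the pole.
We obtain it by combining Demailly's approximation of plurisubharmonic functions
\cite{Demailly92} with Bishop's compactness theorem \cite{Bishop}. (For a fixed
domain, approximation of extremal functions by analytic polyhedra was studied by
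Nivoche \cite{Nivoche}.) The definition of $\mu$ is modeled on Musta\c t\u a's
formula for the log canonical threshold \cite{Mustata}, and Theorem
\ref{th:lower} is a counterpart for real hypersurfaces of the semicontinuity
theorem of Demailly and Koll\'ar \cite{DK}. Its proof adapts a degeneration of
jets due to Ein, Musta\c t\u a and Yasuda \cite{EMY}.

\section{Preliminaries}

We write $K=K_\Omega$ and $S=S_\Omega$. Constants $c,C>0$ may depend on
$\Omega$, $\rho$ and fixed parameters, but never on the point $z$.

\subsection{The two kernels}
Let $A^2(\Omega)$ be the Bergman space, with norm $\|\cdot\|$, and let
$H^2(\Omega)$ be the Hardy space for the surface measure. Then $K(z)$ and $S(z)$
are the suprema of $|f(z)|^2$ over the respective unit balls.

\begin{lemma}\label{le:SK}
For every $\eps>0$ we have $\delta^{1+\eps}\le S/K\le\delta^{1-\eps}$ near
$\partial\Omega$.
\end{lemma}

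\begin{proof}
Chen and Fu \cite[Theorem 1.1]{ChenFu} proved
$S/K\le C\delta|\log\delta|^{2n}$. The other inequality is known with a
logarithmic loss \cite[Theorem 1.1]{Xing}. We give a short proof of the form we
need, with the same tools.

Fix an integer $j>n/\eps$. By Kohn \cite{Kohn}, for large $\tau$ the Bergman
projection $P_\tau$ with weight $e^{-\tau|w|^2}$ is bounded on the Sobolev space
$W^j(\Omega)$. Let $\chi_z$ be a rescaled radial bump function of integral $1$,
centered at $z$ and supported in the ball of radius $\delta(z)/2$. Then
$f=P_\tau(e^{\tau|w|^2}\chi_z)$ is the weighted Bergman kernel with pole $z$.
Thus $f(z)\asymp\|f\|^2\asymp K(z)\ge c$ and $\|f\|_{W^j}\le C\delta^{-n-j}$. The
trace and interpolation inequalities give
$$
\int_{\partial\Omega}|f|^2\le C\|f\|\,\|f\|_{W^1}
\le C\|f\|^{2-1/j}\|f\|_{W^j}^{1/j}\le CK(z)\delta^{-1-n/j}.
$$
Hence $S(z)\ge cK(z)\delta^{1+n/j}$.
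\end{proof}

\subsection{$L^2$ extension and the Green function}

\begin{theorem}[cf. \cite{OT}]\label{th:OT}
Let $W\subset\C^k$ be a bounded pseudoconvex domain, $\varphi$ a
plurisubharmonic function on $W$, and $H$ a complex affine subspace (possibly a
point). Every holomorphic function $f$ on $W\cap H$ has a holomorphic extension
$\tilde f$ to $W$ with
$$
\int_W|\tilde f|^2e^{-\varphi}\le C\int_{W\cap H}|f|^2e^{-\varphi},
$$
where $C$ depends only on $k$ and an upper bound for the diameter of $W$.
\end{theorem}

Fix $z\in\Omega$. The pluricomplex Green function $G$ with pole $z$ is the
supremum of the negative plurisubharmonic functions on $\Omega$ which are at
most $\log|\cdot-z|+O(1)$ near $z$. Clearly
\begin{equation}\label{eq:Gtrivial}
\log\frac{|w-z|}{\operatorname{diam}\Omega}\le G(w)\le\log\frac{|w-z|}{\delta(z)}.
\end{equation}
Put $\Omega_s=\{G<s\}$ for $s<0$. We normalize $dd^c$ so that
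$(dd^c\log|w|)^n$ has mass $1$.

\begin{theorem}\label{th:green}
\begin{enumerate}
\item {\rm(cf.\ \cite{Demailly87})} The function $e^G$ is continuous, $G$ tends
to $0$ at $\partial\Omega$, and $(dd^cG)^n$ is the Dirac mass at $z$.
\item {\rm(cf.\ \cite{Herbort}, \cite{Blocki05}, \cite[Theorem 4.1]{ChenFu})} If
$z$ is close to $\partial\Omega$ and $G(w)\le-1$, then
$$
\delta(z)|\log\delta(z)|^{-C}\le\delta(w)\le\delta(z)|\log\delta(z)|^{C}.
$$
\item {\rm(cf.\ \cite{Blocki14}, \cite{BL})} For all $s<0$ we have
$K_{\Omega_s}(z)\le e^{-2ns}K(z)$.
\end{enumerate}
\end{theorem}

Lempert's proof of (3) is as follows. The function $\log K_{\Omega_s}(z)+2ns$ is
convex in $s$ by Berndtsson's theorem, and bounded above as $s\to-\infty$ by
\eqref{eq:Gtrivial}. Hence it is nondecreasing.

\subsection{Analytic sets of bounded volume}

\begin{lemma}\label{le:bishop}
Given $k>n$ and $A>0$, there is an integer $d\ge1$ with the following property.
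Let $V\ni0$ be a closed analytic subset of $\B^k$ of pure dimension $n$ and
volume at most $A$. Then there is a holomorphic map $\Xi:\{|y|<1/d\}\to\C^d$
which vanishes on $V$ and satisfies
$$
|\Xi(y)|\le1,\qquad\dist(y,V)^d\le d\,|\Xi(y)|.
$$
\end{lemma}

\begin{proof}
For a given $V$, the conclusion for $d$ implies that for $d+1$. So if the lemma
is false, there are sets $V_j$ for which it fails with $d=j$. By Bishop's
theorem \cite{Bishop}, a subsequence converges locally in the Hausdorff sense to
an analytic set $V_\infty\ni0$ of pure dimension $n$.

Choose unitary coordinates $(y',y'')\in\C^n\times\C^{k-n}$ and a polydisc
$U=U'\times U''\Subset\B^k$ centered at $0$ such that $V_\infty$ misses
$\overline{U'}\times\partial U''$. For large $j$ the same is true of $V_j$. Then
$V_j\cap U\to U'$ is a branched covering of degree at most $A/\Vol(U')$. We may
assume that this degree is a constant $r\ge1$.

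Let $y''_1(y'),\dots,y''_r(y')$ be the sheets, and let $\Xi_j(y)$ be the vector
of coefficients of the polynomial
$$
\xi\mapsto\prod_{i=1}^r\xi\cdot\big(y''-y''_i(y')\big).
$$
These are Whitney's canonical defining functions (cf.\ \cite{Chirka}). They are
holomorphic on $U$, bounded uniformly in $j$, and zero on $V_j$. The norm of a
product of $r$ linear forms is comparable to the product of their norms, so
$|\Xi_j(y)|\ge c\dist(y,V_j)^r$. After dividing $\Xi_j$ by a constant we obtain
the conclusion for $V_j$ with $d$ independent of $j$. This is a contradiction.
\end{proof}

\subsection{Semialgebraic functions}
We use freely the Tarski--Seidenberg theorem, semialgebraic choice and the curve
selection lemma (cf.\ \cite{BCR}). We also use Puiseux's theorem with parameters
\cite{Pawlucki}: if $y$ is a bounded semialgebraic map on
$(0,s_0)\times(0,1)^m$, then for some integer $j\ge1$ and some
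$\xi_0\in(0,1)^m$ the map $y(s^j,\xi)$ extends real analytically to a
neighborhood of $(0,\xi_0)$.

Integration does not preserve semialgebraicity, so we introduce a substitute.
Let $u\ge0$ be a bounded semialgebraic function on $[-1,1]^m$. If $m=0$, put
$[u]=u$. If $m\ge1$, put
$$
u^\flat(x')=\sup_{-1\le\alpha<\beta\le1}(\beta-\alpha)
\inf_{\alpha<x_m<\beta}u(x',x_m),\qquad[u]=[u^\flat].
$$

\begin{lemma}\label{le:box}
Let $(u_\tau)$ be a semialgebraic family of such functions.
\begin{enumerate}
\item The function $\tau\mapsto[u_\tau]$ is semialgebraic.
\item There is a constant $C$ such that for all $\tau$ and $0<\eta<1/2$,
$$
[u_\tau]\le\int u_\tau\le C|\log\eta|^m\big([u_\tau]+\eta\sup u_\tau\big).
$$
\item There is a semialgebraic family of maps $\phi_\tau:(0,1)^m\to[-1,1]^m$,
with $\phi_{\tau,i}$ depending only on $\xi_1,\dots,\xi_i$ and affine in
$\xi_i$, such that
$$
u_\tau(\phi_\tau(\xi))\prod_{i=1}^m\frac{\partial\phi_{\tau,i}}{\partial\xi_i}(\xi)
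\ge2^{-m}[u_\tau]\quad\text{for all }\xi.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The family $(u^\flat_\tau)$ is semialgebraic by the Tarski--Seidenberg theorem.
This gives (1) and allows induction on $m$.

For (2), clearly $u^\flat(x')\le\int u(x',x_m)\,dx_m$. Apart from finitely many
points, $[-1,1]$ is a union of open intervals on which $u(x',\cdot)$ is
monotone, and their number is bounded independently of $\tau$ and $x'$. If
$u(x',\cdot)$ is nonincreasing on $(\alpha,\beta)$, then
$u(x',x_m)\le u^\flat(x')/(x_m-\alpha)$ there. The other case is symmetric.
Hence
$$
\int u(x',x_m)\,dx_m\le C\big(|\log\eta|\,u^\flat(x')+\eta\sup u\big).
$$
Since $\sup u^\flat\le2\sup u$, (2) follows by induction.

For (3), choose semialgebraically an interval $(\alpha(x'),\beta(x'))$ which
realizes at least half of the supremum $u^\flat(x')$. If $\phi^\flat$ is the map
for $u^\flat$, take
$\phi=\big(\phi^\flat,\ \alpha\circ\phi^\flat+\xi_m(\beta-\alpha)\circ\phi^\flat\big)$.
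\end{proof}

\section{Proof of Theorem \ref{th:main}}

Fix an integer $q\ge3$. In this section $z$ is sufficiently close to
$\partial\Omega$, and $t>0$ satisfies
\begin{equation}\label{eq:t}
t^q\asymp\delta(z),
\end{equation}
with constants depending only on $\rho$. Put $a=n(q+1)+1$. By the sub-mean value
inequality,
\begin{equation}\label{eq:mean}
|f(w)|\le t^{-a}\|f\|\qquad\text{if }f\in A^2(\Omega)\text{ and }\rho(w)\le-t^{q+1}.
\end{equation}

For integers $k>n$ and $d,b\ge1$, let $\pi:\C^k\to\C^n$ be the projection onto
the first $n$ coordinates. Let $\mathcal Q$ be the compact semialgebraic set of
polynomial maps $Q:\C^k\to\C^d$ of degree $\le b$ with $Q(0)=0$ and $|Q|\le1$ on
$\B^k$. Define the polyhedra
$$
\Pi(r,Q)=\{y\in\C^k:\ |y|\le r,\ |Q(y)|\le r^b\}.
$$

\begin{proposition}\label{pr:poly}
There are integers $k>n$, $d\ge1$ and $b\ge q$, depending only on $n$ and $q$,
with the following property. For every $z$ sufficiently close to
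$\partial\Omega$ there exist $Q\in\mathcal Q$ and a holomorphic map
$h:\Omega\to\C^k$, with $h(z)=0$ and $\pi h(w)=w-z$, such that
\begin{enumerate}
\item $3t^{q+1}\le-\rho(z+\pi y)\le\frac12t^{q-1}$ for all $y\in\Pi(t,Q)$;
\item $h(\Omega_{3\log t})\subset\Pi(t^2,Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Step 1. We construct $h$. By Theorem \ref{th:green}(2),
\begin{equation}\label{eq:strip}
4t^{q+1}\le-\rho\le\tfrac14t^{q-1}\quad\text{on }\overline{\Omega_{-1}}.
\end{equation}
Let $A_j\subset A^2(\Omega)$ be the subspace of functions vanishing to order at
least $j\ge1$ at $z$. Let $f\in A_j$ with $\|f\|\le1$. By \eqref{eq:mean}, the
function $v=j^{-1}\log(t^a|f|)-1$ is at most $-1$ on $\overline{\Omega_{-1}}$.
So the function equal to $\max(v,G)$ on $\Omega_{-1}$ and to $G$ elsewhere is a
competitor in the definition of $G$. Therefore
\begin{equation}\label{eq:schwarz}
|f|\le t^{-a}e^{j(G+1)}\quad\text{on }\overline{\Omega_{-1}}.
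\end{equation}

Put $\nu=a+n+3$, and let $f_1,\dots,f_M$ be an orthonormal basis of
$A_\nu\ominus A_{2\nu}$. Here $M$ is the number of monomials with degree in
$[\nu,2\nu)$, so it depends only on $n$ and $q$.

Suppose that $G(w)=\log t$. Apply Theorem \ref{th:OT} with $H=\{w\}$ and
$\varphi=2(\nu+n)G$. We get a holomorphic function $f$ with
$$
\int_\Omega|f|^2e^{-2(\nu+n)G}\le1,\qquad|f(w)|\ge c_0t^{\nu+n}.
$$
Then $\|f\|\le1$, and $f\in A_\nu$ by \eqref{eq:Gtrivial}. By
\eqref{eq:schwarz}, the component of $f$ in $A_{2\nu}$ is at most
$Ct^{2\nu-a}=Ct^{\nu+n+3}$ in modulus at $w$. Hence
$|(f_1,\dots,f_M)(w)|\ge\frac12c_0t^{\nu+n}$. Define $k=n+M$ and
$$
g=2c_0^{-1}t^{-\nu-n}(f_1,\dots,f_M),\qquad h(w)=(w-z,g(w)).
$$
By \eqref{eq:schwarz} we have $|g|\le Ct^{3-2\nu}e^{\nu G}$ on
$\overline{\Omega_{-1}}$. Using also \eqref{eq:Gtrivial}, we obtain
\begin{align}
|h|&\ge1&&\text{on }\partial\Omega_{\log t},\label{eq:h1}\\
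1+|h|^2&\le t^{-4\nu}&&\text{on }\overline{\Omega_{-1}},\label{eq:h2}\\
|h|&\le Ct^3&&\text{on }\Omega_{3\log t}.\label{eq:h3}
\end{align}

Step 2. The map $h$ is an embedding and $\Omega_{\log t}\Subset\Omega$. By
\eqref{eq:h1}, the set $V=h(\Omega_{\log t})\cap\B^k$ is a closed
$n$-dimensional submanifold of $\B^k$ through $0$. We claim that its volume is
bounded in terms of $n$ and $q$.

On $\Omega_{-1}$ consider the bounded plurisubharmonic functions
$$
u=\log(1+|h|^2)+4\nu\log t-1,\qquad v=5\nu\big(\max(G,2\log t)+1\big).
$$
By \eqref{eq:h2}, $4\nu\log t-1\le u\le-1$. We have $v=0>u$ on
$\partial\Omega_{-1}$, and $v<5\nu(\log t+1)<u$ on $\Omega_{\log t}$. The
comparison principle of Bedford and Taylor and Theorem \ref{th:green}(1) give
$$
\int_{\Omega_{\log t}}(dd^cu)^n\le\int_{\{v<u\}}(dd^cu)^n
\le\int_{\{v<u\}}(dd^cv)^n\le(5\nu)^n.
$$
Since $dd^c\log(1+|y|^2)\ge\frac14dd^c|y|^2$ on $\B^k$, the claim follows.

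Step 3. Let $d$ and $\Xi$ be given by Lemma \ref{le:bishop}, and put $b=d(q+2)$.
Let $Q_0$ be the Taylor polynomial of $\Xi$ of degree $b$ at $0$. By Cauchy's
estimates, $Q=Q_0/((b+1)d^b)$ belongs to $\mathcal Q$, and
$$
|\Xi(y)-Q_0(y)|\le2(d|y|)^{b+1}\quad\text{for }|y|\le1/(2d).
$$
If $y\in\Pi(t,Q)$, then $|\Xi(y)|\le Ct^b$, so $\dist(y,V)\le Ct^{q+2}$. Since
$z+\pi(V)\subset\Omega_{-1}$, assertion (1) follows from \eqref{eq:strip}. If
$y\in h(\Omega_{3\log t})$, then $|y|\le Ct^3\le t^2$ by \eqref{eq:h3}. Thus
$y\in V$, $\Xi(y)=0$ and $|Q(y)|\le Ct^{3(b+1)}\le t^{2b}$. This proves (2).
\end{proof}

We now define $F$. Put
$$
N=q+1,\qquad D_0=a+k+bd,\qquad D=(b+1)D_0+1.
$$
Let $R$ be a real polynomial on $\C^n$ of degree $\le N$ with $-1<R(0)<0$, and
put $t=|R(0)|^{1/q}$. We call $Q\in\mathcal Q$ \emph{admissible} if
$$
R\circ\pi\le-2t^{q+1}\quad\text{on }\Pi(t,Q).
$$
For a holomorphic polynomial $P$ on $\C^k$ and $w\in[-1,1]^{2n}\subset\C^n$, let
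$$
u_{P,Q}(w)=\max\{|P(y)|^2:\ y\in\Pi(t^2,Q),\ \pi y=w\},
$$
with the value $0$ if there is no such $y$. Define
\begin{equation}\label{eq:F}
F(R)=\inf_{Q\text{ admissible}}\ \sup\Big\{|P(0)|^2:\ \deg P\le D,\
\sup_{\B^k}|P|\le t^{-D},\ [u_{P,Q}]\le1\Big\}.
\end{equation}
Set $F(R)=1$ if no $Q$ is admissible or if $R(0)\notin(-1,0)$. The function $F$
is finite, and it is positive since the constant $P=2^{-n}$ is allowed. It is
semialgebraic by Lemma \ref{le:box}(1), and it depends only on $n$ and $q$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let the coefficients of $R$ differ from those of $T^N_z\rho$ by at most
$\delta(z)^2$. Then $t=|R(0)|^{1/q}$ satisfies \eqref{eq:t}, and
\begin{equation}\label{eq:taylor}
|R(w)-\rho(z+w)|\le Ct^{q+2}\quad\text{for }|w|\le t.
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
\tfrac14K(z)\le F(R)\le t^{-6n-1}K(z).
\end{equation}
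The theorem then follows from Lemma \ref{le:SK} by choosing $q>2(6n+1)/\eps$.

Step 1. Take $Q$ and $h$ from Proposition \ref{pr:poly}. By \eqref{eq:taylor},
$Q$ is admissible. Let $P$ be a competitor in \eqref{eq:F}. By Proposition
\ref{pr:poly}(2), we have $|P(h(w))|^2\le u_{P,Q}(w-z)$ on $\Omega_{3\log t}$.
Lemma \ref{le:box}(2) with $\eta=t^{2D}$ gives
$$
\int_{\Omega_{3\log t}}|P\circ h|^2\le\int u_{P,Q}\le C|\log t|^{2n}.
$$
Since $P\circ h$ is holomorphic and takes the value $P(0)$ at $z$, Theorem
\ref{th:green}(3) yields
$$
|P(0)|^2\le C|\log t|^{2n}K_{\Omega_{3\log t}}(z)\le C|\log t|^{2n}t^{-6n}K(z).
$$
This proves the second inequality in \eqref{eq:goal}.

Step 2. Now let $Q$ be any admissible map. Choose $f\in A^2(\Omega)$ with
$\|f\|=1$ and $|f(z)|^2=K(z)$. By \eqref{eq:taylor} we have
$\rho(z+\pi y)\le-t^{q+1}$ on $\Pi(t,Q)$. So $f(z+\pi y)$ is holomorphic near
$\Pi(t,Q)$, and it is bounded there by $t^{-a}$ in view of \eqref{eq:mean}.

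Following Oka, we lift the polyhedron to the graph of $Q$ in
$$
W=\{(y,v)\in\C^k\times\C^d:\ |y|<t,\ |v|<t^b\}.
$$
The volume preserving automorphism $(y,v)\mapsto(y,v-Q(y))$ maps the graph to a
linear subspace, and $W$ to a pseudoconvex domain of diameter at most $6$. By
Theorem \ref{th:OT} there is a holomorphic function $E$ on $W$ with
$\|E\|_{L^2(W)}\le Ct^{-a}$ and
$$
E(y,Q(y))=f(z+\pi y)\quad\text{whenever }(y,Q(y))\in W.
$$
Then $|E|\le Ct^{-D_0}$ on $\frac12W$. Hence the homogeneous part $E_j$ of
degree $j$ of $E$ satisfies
\begin{equation}\label{eq:hom}
|E_j|\le Ct^{-D_0}(2r)^j\quad\text{on }r\overline W,\quad r>0.
\end{equation}
Put
$$
P(y)=\sum_{j\le D_0}E_j(y,Q(y)).
$$
Then $\deg P\le D$ and $P(0)=f(z)$.

If $y\in\B^k$, then $(y,Q(y))\in t^{-b}\overline W$. So \eqref{eq:hom} gives
$|P(y)|\le Ct^{-(b+1)D_0}\le t^{-D}$. If $y\in\Pi(t^2,Q)$, then
$(y,Q(y))\in t\overline W$. So \eqref{eq:hom} gives $|P(y)-f(z+\pi y)|\le Ct$.
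It follows that
$$
[u_{P,Q}]\le\int u_{P,Q}\le2\|f\|^2+Ct^2\le4.
$$
Thus $P/2$ is a competitor in \eqref{eq:F}. Since $Q$ was arbitrary, the first
inequality in \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:curve}]
Let $\delta(z(s))\asymp s^j$. Given $\eps$, take $N$ and $F$ from Theorem
\ref{th:main}. Let $R_s$ be the Taylor polynomial of degree $2j$, in the
variable $s$, of $s\mapsto T^N_{z(s)}\rho$. For small $s$ it differs from
$T^N_{z(s)}\rho$ by less than $\delta(z(s))^2$. The function $F(R_s)$ is
positive and semialgebraic in $s$, so it is comparable to a power of $s$ as
$s\to0^+$. Hence the upper and lower limits of
$\log K(z(s))/|\log\delta(z(s))|$ differ by at most $2\eps$. Let $\eps\to0$ and
apply Lemma \ref{le:SK}.
\end{proof}

\section{Proof of Theorem \ref{th:lower}}

By Lemma \ref{le:SK} it suffices to treat $K$. We may assume that $p=0$, and we
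write $X_m=X_m(0)$ and $c_m=c_m(0)$. We identify $\C^n$ with $\R^{2n}$. By
restricting maps to a real variable $s$, we identify $J_m$ with
$(\R[s]/s^m)^{2n}$.

\medskip
Step 1. We show that for every $m$ and $A$,
\begin{equation}\label{eq:upper}
K(z)\le C\delta(z)^{-c_m/m}\qquad\text{if }|z|\le A\delta(z)\text{ and $z$ is near }0.
\end{equation}

Take a real analytic manifold of codimension $c_m$ contained in $X_m$. Add to
its elements an arbitrary term of degree $m$. This gives a manifold
$\mathcal M$ of polynomial maps $\gamma$ with $\gamma(0)=0$ and
$\rho\circ\gamma=O(|\zeta|^m)$.

Let $\mathcal V$ be the tangent space of $\mathcal M$ at some point. The
$\R[[s]]$-submodule of $\R[[s]]^{2n}$ generated by $\mathcal V$ contains
$s^m\R[[s]]^{2n}$, so its real codimension is at most $c_m$. It is free of rank
$2n$, and by Nakayama's lemma it has a basis consisting of elements of
$\mathcal V$. The determinant of this basis vanishes to order at most $c_m$.
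Hence there is a family $\gamma_\xi\in\mathcal M$, real analytic for $\xi$ near
$[-1,1]^{2n}$, such that
$$
J(r,\theta,\xi):=\det\frac{\partial\gamma_\xi(re^{i\theta})}{\partial\xi}
=r^{c'}J_1(r,\theta,\xi),
$$
where $c'\le c_m$, $J_1$ is real analytic, and $J_1(0,\cdot,\cdot)\not\equiv0$.

Write $\langle\cdot\rangle$ for the mean over
$(\theta,\xi)\in[0,2\pi]\times[-1,1]^{2n}$. By the Weierstrass preparation
theorem, near each point of $\{r=0\}$ the function $J_1$ is a unit times a monic
polynomial in a linear coordinate of $(\theta,\xi)$. Therefore
$\langle\log|J_1|\rangle\ge-C$ for small $r$.

Take $r=c\,\delta(z)^{1/m}$ with $c$ small. For $|\zeta|\le r$ we have
$$
\rho(z+\gamma_\xi(\zeta))\le\rho(z)+Cr^m+C|z|r<0.
$$
Let $f\in A^2(\Omega)$ with $\|f\|\le1$, and put
$\tilde f(\theta,\xi)=f(z+\gamma_\xi(re^{i\theta}))$. The fibers of the maps
$\xi\mapsto\gamma_\xi(\zeta)$ have a uniformly bounded number of isolated points
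\cite{Gabrielov}. So the area formula gives $\langle|\tilde f|^2|J|\rangle\le C$.
By subharmonicity and Jensen's inequality,
$$
\log|f(z)|^2\le\langle\log|\tilde f|^2\rangle
\le\log\langle|\tilde f|^2|J|\rangle-\langle\log|J|\rangle\le C+c_m|\log r|.
$$
This proves \eqref{eq:upper}.

\medskip
It remains to prove the following assertion. If $\kappa>0$ and
$K(z_j)\le\delta(z_j)^{-\kappa}$ for some sequence $z_j\to0$ in $\Omega$, then
$\mu(0)\le\kappa$.

\medskip
Step 2. We replace the sequence by an analytic family. Fix $q\ge3$, and put
$$
R_j=T^{q+1}_{z_j}\rho,\qquad t_j=|\rho(z_j)|^{1/q},\qquad
\alpha=\lfloor\kappa q\rfloor+6n+1.
$$
Let $Q_j$ be given by Proposition \ref{pr:poly}, and let $\chi_{t,Q}$ be the
characteristic function of $\pi(\Pi(t^2,Q))$. By Proposition \ref{pr:poly}(2)
and Theorem \ref{th:green}(3), with $\Omega_s$ defined by the pole $z_j$,
$$
\int\chi_{t_j,Q_j}\ge\Vol(\Omega_{3\log t_j})
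\ge\frac1{K_{\Omega_{3\log t_j}}(z_j)}\ge c\,t_j^{6n+\kappa q}.
$$
Now use Lemma \ref{le:box}(2) with $\eta=t_j^\alpha$, Proposition
\ref{pr:poly}(1) and \eqref{eq:taylor}. They show that for large $j$ the triple
$(t,R,Q)=(t_j,R_j,Q_j)$ satisfies
\begin{equation}\label{eq:T}
0<t<1,\qquad Q\in\mathcal Q,\qquad[\chi_{t,Q}]\ge t^\alpha,\qquad
|R\circ\pi|\le t^{q-1}\ \text{ on }\Pi(t,Q).
\end{equation}

These conditions are semialgebraic. A subsequence of the triples converges to
$(0,R_0,Q_0)$ with $R_0=T^{q+1}_0\rho$. By the curve selection lemma there is a
semialgebraic arc $(t(s),R_s,Q_s)$, real analytic at $s=0$ and starting at this
limit, which satisfies \eqref{eq:T} for small $s>0$.

Apply Lemma \ref{le:box}(3) to $\chi_{t(s),Q_s}$. We obtain maps
$\phi_s:(0,1)^{2n}\to\pi(\Pi(t(s)^2,Q_s))$. Choose a semialgebraic lift
$$
y(s,\xi)\in\Pi(t(s)^2,Q_s),\qquad\pi y(s,\xi)=\phi_s(\xi).
$$
After replacing $s$ by a power of $s$, we may assume that $y$ is real analytic
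near some point $(0,\xi_0)$. Let $t(s)\asymp s^l$. The real $2n\times2n$ matrix
$$
\Lambda(s)=\frac{\partial(\pi y)}{\partial\xi}(s,\xi_0)
$$
is analytic in $s$ and satisfies $\det\Lambda(s)\ge4^{-n}t(s)^\alpha$ for $s>0$.
Thus
\begin{equation}\label{eq:orddet}
\ord_{s=0}\det\Lambda(s)\le l\alpha.
\end{equation}

\medskip
Step 3. Put $m=l(q-1)$. We construct a complex algebraic set $Z\subset J_m$ of
real codimension at most $l\alpha$ such that every $\gamma\in Z$ satisfies
\begin{equation}\label{eq:Z}
\gamma(s)=O(s^{2l}),\qquad R_s(\gamma(s))=O(s^m)\qquad(s\text{ real}).
\end{equation}

Let $Y$ be the set of polynomial maps $\beta:\C\to\C^k$ of degree $<2lb$ with
$$
\beta(s)=O(s^{2l}),\qquad Q_s(\beta(s))=O(s^{2lb}).
$$
Since $Q_s$ is a holomorphic polynomial map, $Y$ is a \emph{complex} algebraic
set. If $\beta\in Y$, then $\beta(s)\in\Pi(t(s),Q_s)$ for small $s>0$. So
$R_s(\pi\beta(s))=O(s^m)$ by \eqref{eq:T}.

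Note that $2l\le m\le2lb$. Let $Z$ be the closure of the image of $Y$ under the
map $\beta\mapsto\pi\beta\bmod s^m$. The image is constructible, so its
Euclidean closure $Z$ is complex algebraic. The conditions \eqref{eq:Z} are
closed conditions on $J_m$, so they hold on $Z$.

If $\xi(s)$ is a real polynomial arc with $\xi(0)$ near $\xi_0$, then
$y(s,\xi(s))\bmod s^{2lb}$ belongs to $Y$. Hence $Z$ contains the image of the
real analytic map
$$
\xi(s)\bmod s^m\ \longmapsto\ \pi y(s,\xi(s))\bmod s^m.
$$
At the constant arc $\xi_0$, the differential of this map is multiplication by
$\Lambda(s)$ on $(\R[s]/s^m)^{2n}$. By \eqref{eq:orddet} and the Smith normal
form, its cokernel has dimension at most $l\alpha$. So $Z$ has real codimension
at most $l\alpha$. We replace $Z$ by an irreducible component of maximal
dimension.

\medskip
Step 4. Condition \eqref{eq:Z} concerns only real $s$, and it involves the
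moving polynomial $R_s$. We remove both defects by degenerating $Z$ to a cone.

For $\sigma\in\C^*$ put $(\sigma\cdot\gamma)(\zeta)=\gamma(\sigma\zeta)$. Let
$\mathcal Z\subset\C\times J_m$ be the closure of
$$
\{(\sigma,\sigma\cdot\gamma):\ \sigma\in\C^*,\ \gamma\in Z\}.
$$
This is an irreducible variety of dimension $\dim Z+1$. Its fiber $Z_0$ over
$\sigma=0$ contains $0$, because $\gamma(0)=0$ for $\gamma\in Z$. Hence
$\dim Z_0=\dim Z$. Moreover $Z_0$ is invariant under the action of $\C^*$.

Let $\gamma\in Z_0$. The nonconstant holomorphic function $\sigma$ on the
irreducible variety $\mathcal Z$ is an open map. So
$\gamma=\lim\sigma_i\cdot\gamma_i$ with $\gamma_i\in Z$ and with \emph{positive}
numbers $\sigma_i\to0$. By \eqref{eq:Z},
$$
R_{\sigma_is}\big((\sigma_i\cdot\gamma_i)(s)\big)\equiv0\mod s^m.
$$
Passing to the limit in the coefficients, we get $R_0(\gamma(s))=O(s^m)$ for real
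$s$. We also get $\gamma(s)=O(s^{2l})$.

The same applies to $e^{i\theta}\cdot\gamma\in Z_0$ for every $\theta$. Thus the
polynomial $R_0(\gamma(\zeta))$ in $\zeta,\bar\zeta$ has no terms of degree
$<m$. Finally,
$$
\rho(\gamma(\zeta))-R_0(\gamma(\zeta))=O(|\zeta|^{2l(q+2)}).
$$
Therefore $Z_0\subset X_m$, so that $c_m\le l\alpha$ and
$$
\mu(0)\le\frac{c_m}m\le\frac{\alpha}{q-1}\le\frac{\kappa q+6n+1}{q-1}.
$$
Letting $q\to\infty$ gives $\mu(0)\le\kappa$. Together with \eqref{eq:upper},
this proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{co:type}]
If $\kappa<\mu(p)$, then Theorem \ref{th:lower} gives $K\ge\delta^{-\kappa}$ near
$p$. Applying the theorem at nearby boundary points $p'$, we get
$\mu(p')\ge\kappa$. So $\mu$ is lower semicontinuous.

Recall that $T$ is the supremum of $\ord(\rho\circ\gamma)/\ord(\gamma-p)$ over
nonconstant holomorphic curves with $\gamma(0)=p$. Both $T$ and $c_m(p)$ are
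unchanged by local holomorphic changes of coordinates. Given $m$, choose
coordinates $w$ centered at $p$ in which
$$
\rho=\operatorname{Re}w_n+(\text{terms involving both $w$ and $\bar w$})+O(|w|^{m+1}).
$$
Let $\gamma\in X_m(p)$. The terms $\zeta^j$ with $j<m$ of $\rho\circ\gamma$ are
those of $\gamma_n/2$, so $\gamma_n=0$. Each of the other $n-1$ components
vanishes to order at least $m/T$. Hence $c_m(p)\ge2m+2(n-1)m/T$. The estimate
for $S$ now follows from Theorem \ref{th:lower}.
\end{proof}

\section{Proof of Proposition \ref{pr:example}}

Put $\Theta=(w,xy,xu^2,x^8,y^8,u^8)$, so that $\Omega=\Theta^{-1}(\B^6)$. This is
a smooth bounded pseudoconvex domain. For small $\sigma>0$ let
$z=(w_0,\sigma,\sigma,0)$, where $w_0>0$ is determined by
$1-|\Theta(z)|^2=\sigma^8$. Then $\delta(z)\asymp\sigma^8$. Define
$$
\ell=\langle\Theta-\Theta(z),\Theta(z)\rangle,\qquad v=xy-\sigma^2.
$$
The functions $(\ell,v,x,u)$ are holomorphic coordinates on $\{x\ne0\}$, and
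\begin{equation}\label{eq:form}
dw\wedge dx\wedge dy\wedge du=\pm w_0^{-1}\,d\ell\wedge dv\wedge\frac{dx}x\wedge du.
\end{equation}

For a small constant $c$ consider the domain
$$
U=\{|\ell|<c\sigma^8,\ |v|<c\sigma^4,\ |xu^2|<c\sigma^4,\
c^{-1}\sigma^{3/2}<|x|<c\sigma^{1/2}\}.
$$
It contains $z$ when $\sigma$ is small. On $U$ we have $|y|\le2c\sigma^{1/2}$ and
$|u|^2\le\sigma^{5/2}$. Hence $|\Theta-\Theta(z)|\le Cc\sigma^4$, with $C$
independent of $c$. Since
$$
|\Theta|^2=1-\sigma^8+2\operatorname{Re}\ell+|\Theta-\Theta(z)|^2,
$$
it follows that $U\subset\Omega$ if $c$ is small.

In the new coordinates $U$ is a Reinhardt domain. So the Laurent monomials in
$A^2(U)$ form an orthogonal basis, and only the powers $x^j$, $j\in\mathbb Z$,
are nonzero at $z$. Put $\Gamma=c\sigma^{-1/2}$. By \eqref{eq:form},
$$
\|x^j\|^2_{L^2(U)}\asymp\sigma^{28}\int_{\sigma/\Gamma}^{\sigma\Gamma}r^{2j-2}\,dr
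\asymp\frac{\sigma^{27+2j}\,\Gamma^{|2j-1|}}{|2j-1|}
$$
uniformly in $j$. Since $2j-1$ is never zero,
\begin{equation}\label{eq:exK}
K_\Omega(z)\le K_U(z)\asymp\sigma^{-27}\sum_j|2j-1|\,\Gamma^{-|2j-1|}
\asymp\sigma^{-27+1/2}.
\end{equation}

Now let $\Psi:\B^4\to\Omega$ be holomorphic with $\Psi(0)=z$, and regard
$\ell,v,x,y,u$ as functions on $\B^4$ through $\Psi$. The Schwarz--Pick lemma for
$\Theta\circ\Psi:\B^4\to\B^6$ shows that on $\frac12\B^4$,
$$
|\ell|\le C\sigma^8,\qquad|v|\le C\sigma^4,\qquad|xu^2|\le C\sigma^4.
$$
In particular $|xy|\ge\sigma^2/2$ there, so $\sigma^2/2\le|x|\le1$. Thus $\log x$
and $x^{1/2}$ have holomorphic branches on $\frac12\B^4$. We apply Cauchy's
estimates to $\ell$, $v$ and $ux^{1/2}$, and the gradient estimate for harmonic
functions to $\log|x|$. Since $u(0)=0$ and $x(0)=\sigma$, we get at the origin
$$
|d\ell|\le C\sigma^8,\qquad|dv|\le C\sigma^4,\qquad|dx/x|\le C|\log\sigma|,
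\qquad|du|\le C\sigma^{3/2}.
$$
By \eqref{eq:form}, $|\det\Psi'(0)|^2\le C\sigma^{27}|\log\sigma|^2$. Combined
with \eqref{eq:exK} and $\sigma^{1/2}\asymp\delta(z)^{1/16}$, this proves the
proposition. \qed

\end{document}
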